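\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage{stmaryrd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{construction}[equation]{Construction}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\zr}[1]{\llbracket #1\rrbracket}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\DeclareMathOperator{\poly}{poly}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Dimension Expanders via Polynomial Remainders}
\author{Claude}
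\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dimension expander is a short list of linear maps $A_i:\F^n\to\F^n$ under which every subspace that is not too large grows by a constant factor. Forbes and Guruswami built explicit constant-degree dimension expanders over polynomially large fields, through a chain of reductions that starts from the subspace designs of Guruswami and Kopparty.

We prove their theorem directly, by counting the roots of one determinant. Our maps send a polynomial $f$ of degree less than $n$ to the remainder $x^nf \bmod P_i$, where the $n$ roots of $P_i$ form a geometric progression. The analysis takes under a page and uses only Gaussian elimination and basic facts about determinants and polynomials.

The shorter proof also gives better parameters. It expands dimension $\eps n$ to $\eta n$ with $\ceil{\frac1\eps+\frac1{1-\eta}}$ maps instead of $\Theta\bigl(\frac{1}{\eps^2(1-\eta)^2}\bigr)$, over fields of linear size. This meets the bound from the probabilistic method, and over algebraically closed fields the expansion of our maps is exactly optimal.
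\end{abstract}

\tableofcontents

\section{Introduction}

Many objects of pseudorandomness have a counterpart in linear algebra, obtained by replacing sets with subspaces and cardinality with dimension. For vertex expanders the counterpart is the \emph{dimension expander}. As with graphs, a random choice works very well, and the difficulty is to write down an example.

The first constant-degree examples depended on substantial theorems about groups \cite{LZ08,BY13}. Forbes and Guruswami \cite{FG15} showed that, when the field is polynomially large, the algebra of univariate polynomials is enough. Their proof has two layers. The lower layer is a determinant argument of Guruswami and Kopparty \cite{GK16}, which produces subspace designs. The upper layer turns the designs into rank condensers and the condensers into expanders. Guruswami, Resch and Xing \cite{GRX18} later obtained lossless expansion from subspace designs by a more elaborate reduction.

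In this paper we remove the upper layer. For a suitable choice of maps, a determinant argument of the Guruswami--Kopparty kind proves expansion directly. We give that argument in full. It yields a single inequality between the dimension of a subspace and the dimension of its image, and every case of the main theorem of \cite{FG15} follows by substitution.

\paragraph{Organization:} Section~\ref{sec:overview} gives the definition, the statement to be proved and the idea of the proof. Section~\ref{sec:notation} fixes notation. Section~\ref{sec:constr} compares our approach with earlier ones and then gives the formal statements and proofs. Section~\ref{sec:open} lists what remains open.

\section{Dimension Expanders}\label{sec:overview}

The following notion is due to Barak, Impagliazzo, Shpilka and Wigderson \cite{BISW04}. We parameterize it as in \cite{FG15}.

\begin{definition}
Linear maps $A_0,\ldots,A_{d-1}:\F^n\to\F^n$ form an \textbf{$(\eps,\alpha)$-dimension expander of degree $d$} if
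\[
\dim\sum_i A_i(V)\ge\alpha\dim V
\]
for every subspace $V\subseteq\F^n$ with $\dim V\le\eps n$. The expander is \textbf{explicit} if the matrix of each $A_i$ can be computed with $\poly(n,\log d)$ field operations.
\end{definition}

Adding maps cannot hurt, so only upper bounds on the degree matter. For $1\le\alpha<1/\eps$, the probabilistic method gives such expanders over $\F_q$ once $d\ge\alpha+\frac{1}{1-\alpha\eps}+o_q(1)$ \cite{FG15}. The explicit result that we reprove is the following.

\begin{theorem*}[Forbes and Guruswami \cite{FG15}, Main Theorem]
If $|\F|\ge\poly(n)$, then $\F^n$ has
\begin{enumerate}
\item for $0<\eps\le\eta<1$, an explicit $(\eps,\eta/\eps)$-dimension expander of degree $O\bigl(\frac{1}{\eps^2(1-\eta)^2}\bigr)$;
\item for every integer $c\ge1$, $0<\eps<1/c$ and $0<\delta\le1$, an explicit $(\eps,(1-\delta)c)$-dimension expander of degree at most $\frac{c^2}{\delta(1-\eps c)}$.
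\end{enumerate}
\end{theorem*}

\smallskip\noindent\textbf{Our Work.} View $\F^n$ as the polynomials of degree less than $n$. Take polynomials $P_0,\ldots,P_{d-1}$ of degree $n$, and let $A_i(f)$ be the remainder of $x^nf$ modulo $P_i$. Suppose that every $A_i$ sends an $r$-dimensional space $V$ into the same $u$-dimensional space $U$. The idea is to put the input and the output side by side in one space of polynomials,
\[
S=U\oplus x^nV .
\]
For every $i$, the space $S$ contains $r$ independent multiples of $P_i$, of the form $x^nf-A_i(f)$ with $f\in V$.

The folded Wronskian of $S$ is a determinant that detects such multiples when the roots of $P_i$ lie in geometric progression. It is a nonzero polynomial with at most $r(n-r)+u(n-u)$ nonzero roots, and each $P_i$ forces $r(n-u)$ of them. Hence
\begin{equation}\label{eq:main}
d\cdot r(n-u)\le r(n-r)+u(n-u).
\end{equation}
For $r>0$ and $u<n$ this reads $\frac ur\ge d-\frac{n-r}{n-u}$, which is the expansion we want.

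\begin{theorem*}[Informal version of Theorem~\ref{thm:main}]
Let $1\le\alpha<1/\eps$ and $d=\ceil{\alpha+\frac{1-\eps}{1-\alpha\eps}}$. Over every field with more than $dn$ elements, $\F^n$ has an explicit $(\eps,\alpha)$-dimension expander of degree $d$.
\end{theorem*}

The choices $\alpha=\eta/\eps$ and $\alpha=c$ give the two parts of the Forbes--Guruswami theorem (Corollary~\ref{cor:fg}).

\section{Notation}\label{sec:notation}

We write $\zr{m}=\{0,\ldots,m-1\}$. The space $\F[x]^{<n}$ of polynomials of degree less than $n$ is identified with $\F^n$ through coefficients. The order of $\omega\in\F\setminus\{0\}$ is its multiplicative order, which may be infinite. Roots of polynomials are counted with multiplicity. As usual, algorithms are assumed able to list distinct elements of $\F$.

\section{Constructions of Dimension Expanders}\label{sec:constr}

\subsection{Previous Constructions}

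None of the results in this subsection is assumed in our proofs, but several of the ideas are used.

\smallskip\noindent\textbf{Groups:} Lubotzky and Zelmanov \cite{LZ08} used property $T$ to construct constant-degree dimension expanders in characteristic zero; see also Harrow \cite{Har08}. Bourgain and Yehudayoff \cite{BY13} constructed constant-degree monotone expanders from expansion in $\mathrm{SL}_2(\mathbb{R})$. By an argument of Dvir and Shpilka \cite{DS11}, these give dimension expanders over every field, including the small fields that our method does not reach.

\smallskip\noindent\textbf{Subspace Designs:} The closest work is that of Forbes and Guruswami \cite{FG15}. They quote the design theorem of \cite{GK16}, dualize it to a lossless rank condenser, and average to get a lossy condenser. They then tensor $V$ with $\F^c$, discard some dimension if the result is too large, and condense back to $\F^n$. Guruswami, Resch and Xing \cite{GRX18} instead evaluate linearized polynomials whose coefficients are restricted to a subspace design. They obtain $\bigl(\frac{1-\zeta}{d},(1-\zeta)d\bigr)$-expanders of degree $d=O_\zeta(1)$ over finite fields of size $\Omega(n)$. In both papers, a design theorem has to be proved and a reduction has to be carried out on top of it.

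\smallskip\noindent\textbf{Wronskians:} Our tool is the one behind the design theorem. The nonvanishing of the folded Wronskian is due to Forbes and Shpilka \cite{FS12}. Discarding its roots at zero is due to Forbes, Saptharishi and Shpilka \cite{FSS14}. Comparing its degree with the multiplicities of its roots along geometric progressions is the method of Guruswami and Kopparty \cite{GK16}; see Kopparty and Saraf \cite{KS26} for a recent refinement. Our count is also modelled on the classical Pl\"ucker formula for the ordinary Wronskian, which Eisenbud and Harris \cite{EH83} used to show that Schubert varieties of osculating flags meet in the expected dimension. What we add is the choice of maps, the space $U\oplus x^nV$, and the root count adapted to that space.

\smallskip\noindent\textbf{Quivers:} Reineke \cite{Rei22} showed, non-constructively, that \eqref{eq:main} describes the expansion of \emph{generic} matrices over an algebraically closed field. He used the theory of subrepresentations of general quiver representations, whose relation to Schubert calculus is developed in \cite{CB96,DSW07}. Jezernik and Reineke \cite{JR26} study how nearly random matrices over a finite field attain the generic expansion. So the inequality itself is a known benchmark. We know of no earlier explicit construction that attains it.

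\subsection{Our Construction}

\begin{construction}\label{constr}
Let $n\ge1$ and $d\ge2$, and let $\omega\in\F\setminus\{0\}$ have order at least $dn$. For $i\in\zr{d}$ put
\[
P_i(x)=\prod_{j\in\zr{n}}\bigl(x-\omega^{in+j}\bigr),
\]
and define $A_i:\F[x]^{<n}\to\F[x]^{<n}$ by $A_i(f)=x^nf \bmod P_i$.
\end{construction}

The matrix of $A_i$ is the $n$-th power of the companion matrix of $P_i$. It is invertible because $P_i(0)\ne0$. The next proposition is the whole analysis.

\begin{proposition}\label{prop:main}
Let $A_0,\ldots,A_{d-1}$ be the maps of Construction~\ref{constr}. If $V\subseteq\F[x]^{<n}$ has dimension $r\ge1$ and $U=\sum_iA_i(V)$ has dimension $u$, then
\[
d\cdot r(n-u)\le r(n-r)+u(n-u).
\]
\end{proposition}

\begin{proof}
The space $S=U\oplus x^nV\subseteq\F[x]^{<2n}$ has dimension $s=r+u$. For a basis $g_0,\ldots,g_{s-1}$ of $S$, let
\[
W(x)=\det\bigl(g_j(\omega^kx)\bigr)_{k,j\in\zr{s}},
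\]
with rows indexed by $k$ and columns by $j$. A change of basis multiplies $W$ by a nonzero constant, so each of the three steps below may use its own basis.

\medskip\noindent\underline{The degree.} By Gaussian elimination, $U$ and $V$ each have a basis of monic polynomials of distinct degrees. These give a monic basis of $S$ with distinct degrees $e_j<2n$. Column $j$ has degree $e_j$, with leading coefficients $(\omega^{ke_j})_{k}$. So the coefficient of $x^{\sum_je_j}$ in $W$ is the Vandermonde determinant of the elements $\omega^{e_j}$, which are distinct because $\omega$ has order at least $2n$. Thus $W\ne0$ and
\[
\deg W=\sum_je_j\le rn+\sum_{a\in\zr{r}}(n-1-a)+\sum_{a\in\zr{u}}(n-1-a).
\]

\medskip\noindent\underline{The root at zero.} Eliminating from the other end, $U$ and $V$ each have a basis whose members vanish to distinct multiplicities at $0$. A power of $x$ that divides $g_j$ divides all of column $j$, so $W$ vanishes at $0$ with multiplicity at least
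\[
rn+\sum_{a\in\zr{r}}a+\sum_{a\in\zr{u}}a .
\]
Subtract this from the degree bound, using $\sum_{a\in\zr{m}}(n-1-2a)=m(n-m)$. We find that $W$ has at most $r(n-r)+u(n-u)$ nonzero roots.

\medskip\noindent\underline{The roots forced by $P_i$.} Fix $i$. As $f$ runs over a basis of $V$, the $r$ polynomials $x^nf-A_i(f)$ lie in $S$ and are divisible by $P_i$. They are independent, since their components in $x^nV$ are. Extend them to a basis of $S$, and expand $W$ as a sum over permutations.

Any one term takes its entries in these $r$ columns from some rows $k_0<\cdots<k_{r-1}$, and is therefore divisible by $\prod_{a\in\zr{r}}P_i(\omega^{k_a}x)$. There are only $r+u$ rows, so $0\le k_a-a\le u$. For every $b\in\zr{n-u}$ we then have $k_a-a+b\in\zr{n}$, which means that $P_i(\omega^{k_a}x)$ vanishes at $x=\omega^{in+b-a}$. For fixed $a$ these $n-u$ points are distinct. Hence every term, and so $W$ itself, is divisible by
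\[
Q_i(x)=\prod_{a\in\zr{r}}\ \prod_{b\in\zr{n-u}}\bigl(x-\omega^{in+b-a}\bigr).
\]

\medskip
To finish, note that $r\le u$ because $A_0$ is invertible. So the exponents $in+b-a$ in $Q_i$ lie in the interval $[in-u,\,(i+1)n-u)$. These $d$ intervals partition a run of $dn$ consecutive integers, and $\omega$ has order at least $dn$, so the $Q_i$ are pairwise coprime. Their product therefore divides $W$, which thus has at least $d\cdot r(n-u)$ nonzero roots.
\end{proof}

It remains to restate the inequality in terms of $\eps$ and $\alpha$, and to find $\omega$.

\begin{theorem}\label{thm:main}
Let $n\ge1$, $\eps>0$ and $1\le\alpha<1/\eps$, and put
\[
d=\min\left\{\ceil{\alpha+\frac{1-\eps}{1-\alpha\eps}},\ 2n\right\}.
\]
If $|\F|>dn$, and in particular if $|\F|>2n^2$, then Construction~\ref{constr} gives an explicit $(\eps,\alpha)$-dimension expander of degree $d$ in $\F^n$.
\end{theorem}

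\begin{proof}
\underline{Expansion.} Note that $d\ge2$. Suppose that some $V$ of dimension $r\le\eps n$ has $u=\dim\sum_iA_i(V)<\alpha r$. Then $r\ge1$ and $u<n$, so Proposition~\ref{prop:main} gives
\[
d\le\frac ur+\frac{n-r}{n-u}<\alpha+\frac{1-r/n}{1-\alpha r/n}\le\alpha+\frac{1-\eps}{1-\alpha\eps}.
\]
The last step holds because $\frac{1-t}{1-\alpha t}$ is nondecreasing on $[0,\eps]$ when $\alpha\ge1$. The first inequality also gives $d\le u+(n-r)<2n$. Together these contradict the definition of $d$.

\medskip\noindent\underline{Explicitness.} Let $N=dn\le2n^2$. Fewer than $N^2$ elements have order less than $N$, since each is a root of $x^k-1$ for some $1\le k<N$. So any $N^2$ nonzero elements include a valid $\omega$. If $\F$ does not have that many, we try all of them, and a generator of $\F\setminus\{0\}$ has order $|\F|-1\ge N$. Each trial takes at most $N$ multiplications. Given $\omega$, each $A_i$ is computed by polynomial division in $\poly(n)$ operations.
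\end{proof}

The main theorem of \cite{FG15} is now a matter of substitution.

\begin{corollary}\label{cor:fg}
If $|\F|>2n^2$, then $\F^n$ has
\begin{enumerate}
\item for $0<\eps\le\eta<1$, an explicit $(\eps,\eta/\eps)$-dimension expander of degree at most $\ceil{\frac1\eps+\frac1{1-\eta}}\le\frac{3}{\eps(1-\eta)}$;
\item for every integer $c\ge1$, $0<\eps<1/c$ and $0<\delta\le1$, an explicit $(\eps,c)$-dimension expander of degree at most $\frac{c^2}{\delta(1-\eps c)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first part, take $\alpha=\eta/\eps$ in Theorem~\ref{thm:main}. For the second, the identity map suffices if $c=1$. If $c\ge2$, take $\alpha=c$. The degree is at most
\[
c+1+\frac1{1-\eps c}\le\frac{c+2}{1-\eps c}\le\frac{c^2}{\delta(1-\eps c)}.\qedhere
\]
\end{proof}

\begin{remark}
The exact constants of \cite{FG15} are covered as well. Both parts of their main theorem specialize their Theorem~7.2. For $\gamma\in[0,1]$ with $\kappa=1-(1-\gamma)\eps c>0$, that theorem gives expansion $\alpha=(1-\gamma)(1-\delta)c$ with degree $c\ceil{c/(\delta\kappa)}$ whenever $|\F|>c^2n^3$. If $\alpha\le1$, the identity map does this. Otherwise $c\ge2$, so $|\F|>2n^2$. Since $\alpha\le c$ and $1-\alpha\eps\ge\kappa$, Theorem~\ref{thm:main} gives degree at most $c+1+1/\kappa\le c^2/\kappa$.
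\end{remark}

\begin{remark}
The expanders are lossless. For $d\ge3$ and $|\F|>dn$, Theorem~\ref{thm:main} gives a $\bigl(\frac1{2d},d-2\bigr)$-dimension expander of degree at most $d$, because here $\frac{1-\eps}{1-\alpha\eps}=\frac{2d-1}{d+2}<2$. For $\eps=\frac12$, three maps already expand by the factor $\frac{5-\sqrt5}{2}\approx1.38$, which solves $\alpha+\frac1{2-\alpha}=3$.
\end{remark}

\begin{remark}
Proposition~\ref{prop:main} cannot be improved when $\F$ is algebraically closed. Reineke \cite[Proposition~3.4]{Rei22} proves the following for such $\F$: if $d\ge2$ and the integers $0\le r,u\le n$ satisfy \eqref{eq:main}, then \emph{any} $d$ linear maps $\F^n\to\F^n$ send some $r$-dimensional subspace into a common $u$-dimensional subspace. Hence the maps of Construction~\ref{constr} maximize $\min_{\dim V=r}\dim\sum_iA_i(V)$ for all $r$ at once.
\end{remark}

\section{Open Questions}\label{sec:open}

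\begin{enumerate}
\item Our construction needs $dn$ distinct powers of $\omega$. Is there a comparably short construction of constant-degree dimension expanders over $\F_2$?
\item For given $d$ and $n$, how small can a field be and still admit $d$ matrices that satisfy \eqref{eq:main} for every subspace? Proposition~\ref{prop:main} shows that more than $dn$ elements are enough.
\end{enumerate}

\end{document}
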